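# The Gupta–Sidki groups have intermediate growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every periodic GGS-group acting on a regular rooted tree of prime degree has intermediate word growth. In particular, this holds for the Gupta–Sidki $p$-groups. Neither hypothesis can be dropped. In all but finitely many non-prime prime-power degrees we construct a periodic regular branch GGS-group of exponential growth. In every degree at least $3$, the GGS-group with constant defining vector contains a free subsemigroup of rank two.

## 1. Introduction

Let $X=\mathbb Z/m\mathbb Z$, and let $X^*$ be the rooted tree of finite words over $X$. Automorphisms act on the right. The *section* $g_v$ of $g$ at a vertex $v$ is defined by $(vw)g=(vg)(wg_v)$, so that $(gg')_v=g_v\,g'_{vg}$.

Fix a non-zero vector $\mathbf e=(e_1,\dots,e_{m-1})\in X^{m-1}$, and put $e_0=0$. Let $a$ add $1$ to the first letter of a word. Let $b$ fix the first level, with sections $b_0=b$ and $b_x=a^{e_x}$ for $x\ne0$. Then $G=\langle a,b\rangle$ is the *Grigorchuk–Gupta–Sidki group*, or *GGS-group*, with defining vector $\mathbf e$.

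For a prime power $m=p^r$, Vovkivsky [V] proved that $G$ is periodic if and only if

$$\sum_{x\in p^iX}e_x\equiv0\pmod{p^{i+1}}\qquad(0\le i<r).\tag{1.1}$$

The Gupta–Sidki groups [GS] are the case where $m=p$ is an odd prime and $\mathbf e=(1,-1,0,\dots,0)$. Di Domenico, Fernández-Alcober and Gavioli [DFG] studied branch structures of GGS-groups in all prime-power degrees. Here we study their growth.

### Previous results

Grigorchuk [Gri] constructed the first groups of intermediate growth. His method rests on a strict contraction of word length on passing to sections. Bartholdi and Šunić [BŠ] extended it to a large class of spinal groups, which does not include the Gupta–Sidki groups.

Among GGS-groups, intermediate growth is known for the non-periodic group with $m=3$ and $\mathbf e=(1,0)$, by Fabrykowski–Gupta [FG] and Bartholdi–Pochon [BP]. Francoeur [F] extended this to a family of spinal groups on the ternary tree.

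The Gupta–Sidki groups are known to be amenable [BKN], and lower bounds on growth are given in [B05]. An unpublished preprint of Bartholdi [B02] proposed a statistical approach to upper bounds for a class containing them. To my knowledge it did not lead to an accepted proof, and the growth type of the Gupta–Sidki groups has remained open since their construction in 1983.

### New results

**Theorem A.** *Let $p$ be a prime. Every periodic GGS-group on the $p$-adic tree has intermediate growth. In particular, all Gupta–Sidki groups have intermediate growth.*

The analogous statement for the trees considered in [DFG] is false.

**Theorem B.** *Let $p$ be a prime and suppose that $p^{r-1}\ge217$. There is a periodic regular branch GGS-group on the $p^r$-adic tree that has exponential growth.*

An elementary observation shows that periodicity is also needed.

**Proposition C.** *For $m\ge3$ and $\mathbf e=(1,\dots,1)$, the elements $ba^{-1}$ and $b^2a^{-2}$ generate a free semigroup.*

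The proof of Theorem A is by contradiction, and we do not extract an explicit upper bound on the growth function.

### Outline of the proof of Theorem A

If the growth is exponential, there is a long random word without cancellation whose consecutive blocks are almost independent. Each $b$-syllable of the word uses a different boundary point of the tree. Let $u$ be the conditional probability, given the later blocks, that a boundary point has been used by the earlier ones.

A martingale estimate and a resampling argument give two conditionally independent versions $g,g'$ of one block. They have almost maximal entropy, and they move $u$ in almost the same way.

On the other hand, wherever $g$ and $g'$ differ, periodicity gives a power of $g'g^{-1}$ that rotates infinitely many $p$-point sets. The function $u$ oscillates on many of these sets. So $g$ and $g'$ must agree on a definite proportion of the tree, which costs too much entropy.

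We use inverted orbits [BE], the cocycle of germs [E], and the reduction to incompressible elements [BP, F]. The resampling step is a form of Maurey's empirical method.

**Conventions.** In Sections 2–5, $m=p$ is prime and $G$ is periodic. Logarithms without a base are natural. We write $H$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information. All probability spaces are finite.

## 2. Incompressible elements

A *ray* is an infinite word over $X$. It *passes through* its finite prefixes. A vertex $w$ is *below* $v$ if $v$ is a proper prefix of $w$. Put $o=000\cdots$, and define the *gate* of a vertex $w$ by

$$\Gamma(w)=\{wxo:x\in X\}.$$

We say that a ray $x_1x_2\cdots$ *steers* the vertices $x_1\cdots x_{j-1}y$ with $j\ge1$ and $e_{y-x_j}\ne0$. These vertices do not lie on the ray, and none is below another.

Each $g\in G$ acts on the first level as a translation $x\mapsto x+\alpha(g)$, and all its sections lie in $G$. Hence steering is a $G$-invariant relation.

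Let $|g|$ be the least $k$ for which there is an expression

$$g=a^{s_0}b^{\epsilon_1}a^{s_1}\cdots b^{\epsilon_k}a^{s_k},\qquad \epsilon_i\ne0.\tag{2.1}$$

This length gives the same growth type as ordinary word length.

For any word (2.1), let $\zeta_i$ be the ray sent to $o$ by the prefix preceding $b^{\epsilon_i}$. If the word is shortest, then $\zeta_i$ and $\zeta_{i+1}$ have different first letters. The product rule for sections gives:

> **(2.2)** If $w$ is not the root, then $g_w$ is a product of $k$ factors. The $i$-th factor is $b^{\epsilon_i}$ if $\zeta_i$ passes through $w$, a power of $a$ if $\zeta_i$ steers $w$, and trivial otherwise.

Thus the sections of $g$ along a ray $\zeta$ are eventually equal to $b^{\Lambda_g(\zeta)}$, where

$$\Lambda_g(\zeta)=\sum_{i:\,\zeta_i=\zeta}\epsilon_i\in\mathbb F_p.$$

In particular, $\Lambda_g$ depends only on $g$, and

$$\Lambda_{gg'}(\zeta)=\Lambda_g(\zeta)+\Lambda_{g'}(\zeta g),\qquad \Lambda_{g_v}(\zeta)=\Lambda_g(v\zeta).\tag{2.3}$$

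Let $S(g)$ be the support of $\Lambda_g$. Then $S(g^{-1})=S(g)g$ and $\#S(g)\le|g|$. By (2.2), the sum $\sum_{v\in X^j}|g_v|$ is at most $|g|$, and it equals $\#S(g)$ for all large $j$.

Call $g$ *incompressible* if $\#S(g)=|g|$. A word (2.1) is a shortest word for an incompressible element exactly when its rays $\zeta_i$ are distinct. In that case they enumerate $S(g)$. This property passes to inverses and to subwords consisting of consecutive syllables.

**Lemma 1.** *Let $g$ be incompressible, and let $\zeta_1,\dots,\zeta_k$ be the rays of a shortest word for $g$.*

*(a) Every section $g_v$ is incompressible, and $|g_v|$ is the number of rays of $S(g)$ through $v$. Moreover, $|g_{vx}|\le(|g_v|+1)/2$ for $x\in X$.*

*(b) If some ray of $S(g)$ passes through $w$, then $S(g)$ meets $\Gamma(w)$.*

*(c) If $i<j$ and both $\zeta_i,\zeta_j$ pass through a vertex $w$ other than the root, then $\zeta_l$ steers $w$ for some $i<l<j$.*

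*Proof.* (a) By (2.2), $|g_v|$ is at most the number of rays through $v$. By (2.3), that number is $\#S(g_v)\le|g_v|$. The last assertion holds because consecutive rays of a shortest word for $g_v$ have different first letters.

(b) The first ray of a shortest word for $g_w$ has the form $xo$. So $wxo\in S(g)$.

(c) Otherwise two $b$-syllables in (2.2) would merge, contradicting (a). ∎

Let $\mathcal I_n$ be the set of incompressible elements of length $n$. Its cardinality is submultiplicative in $n$, so

$$h=\lim_{n\to\infty}\frac1n\log\#\mathcal I_n=\inf_{n\ge1}\frac1n\log\#\mathcal I_n$$

exists. The next lemma is a case of Francoeur's criterion [F]. We include a proof.

**Lemma 2.** *If $G$ has exponential growth, then $h>0$.*

*Proof.* The number $\sigma_n$ of elements of length $n$ is $e^{\omega n+o(n)}$ for some $\omega>0$. Suppose $h\le0$. Choose $l$ with $2\max(1,\#\mathcal I_l)\le e^{\omega l/2}$, and then $\gamma>0$ with $\sigma_l^\gamma\le e^{\omega l/4}$. Choose $j$ so that every compressible $f$ of length $l$ satisfies $\sum_{v\in X^j}|f_v|<l$.

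Write each element $g$ of length $kl$ as a product of $k$ elements of length $l$. At most $e^{3\omega lk/4}$ elements have at most $\gamma k$ compressible factors.

Every other element satisfies $\sum_{v\in X^j}|g_v|\le(l-\gamma)k$. It is determined by these sections and by its action on $X^j$. So there are at most $e^{\omega(l-\gamma)k+o(k)}$ such elements. As $k\to\infty$, the two bounds contradict $\sigma_{kl}=e^{\omega kl+o(k)}$. ∎

For $g$ incompressible and $R\ge2$, put

$$T_R(g)=\{v:|g_v|>R\}.$$

By Lemma 1(a),

$$|g_{vx}|\le\tfrac23|g_v|\qquad(v\in T_R(g),\ x\in X).\tag{2.4}$$

For each $j\ge0$, the vertices with $R(3/2)^j<|g_v|\le R(3/2)^{j+1}$ therefore form an antichain. There are at most $(2/3)^j|g|/R$ of them. Summing over $j$ gives

$$\#T_R(g)\le3|g|/R.\tag{2.5}$$

If $|g|>R$, let $\partial_R(g)$ be the set of vertices outside $T_R(g)$ whose parents lie in $T_R(g)$. Every ray passes through exactly one of them, and $\#\partial_R(g)\le3p|g|/R$.

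Call a finite sequence of rays a *chain* if it has property (c) of Lemma 1. A term of a chain *properly steers* $w$ if it steers $w$, and both an earlier term and a later term pass through $w$. The next lemma shows that most terms of a long chain properly steer many vertices.

**Lemma 3.** *In a chain of $k$ rays, let $N_M(i)$ be the number of vertices of level at most $M$ properly steered by the $i$-th term. With $\theta=1-\frac1{2p}$,*

$$\sum_{i=1}^k2^{-N_M(i)}\le\theta^Mk+(4p)^M.$$

*Proof.* We use induction on $M$. The cases $M=0$ and $k=0$ are trivial.

Choose $y\in X$ that is the first letter of at least $k/p$ terms. Cut the chain into three intervals, the middle one running from the first such term to the last. Split each interval according to the first letter $x$, and delete that letter from each term. This produces at most $3p$ chains.

Call one of these chains *active* if it comes from the middle interval and $e_{y-x}\ne0$. In the original chain, all its terms properly steer $y$. By property (c), the active chains have at least $k/p-1$ terms in total. The induction hypothesis gives

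$$\sum_i2^{-N_{M+1}(i)}\le\theta^M\Big(k-\frac12\Big(\frac kp-1\Big)\Big)+3p(4p)^M\le\theta^{M+1}k+(4p)^{M+1}.\qquad∎$$

## 3. A consequence of periodicity

Let $u$ be a finitely supported function on the set of rays, and let $\|u\|$ be its $\ell^2$-norm. The group acts isometrically by $(ug)(\xi)=u(\xi g^{-1})$. For a vertex $z$, write $u^z(\xi)=u(z\xi)$.

Define the *energy* of $u$ along a ray $\zeta$ by

$$\mathcal E(u,\zeta)=\sum_{w\text{ steered by }\zeta}\Big(\max_{\Gamma(w)}u-\min_{\Gamma(w)}u\Big)^2.$$

The following lemma is the only point in the upper bound where periodicity and primality are essential.

**Lemma 4.** *For every $L$ there is $C_L>0$ with the following property. Let $g\ne g'$ have length at most $L$, with $\alpha(g)=\alpha(g')$. Then there is a ray $\zeta\in S(g)\cup S(g')$ such that*

$$\mathcal E(u,\zeta)\le C_L\big(1+\|ug-ug'\|^2\big)$$

*for every finitely supported $u$ with values in $[0,1]$.*

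*Proof.* There are finitely many such pairs, so we may fix $g,g'$. Put $d=g'g^{-1}$.

By (2.3), $\beta(f)=\sum_\zeta\Lambda_f(\zeta)$ defines a homomorphism $G\to\mathbb F_p$. If $f\in G$ fixes the first level, then

$$\alpha(f_y)=\sum_{x\in X}e_{y-x}\,\beta(f_x)\qquad(y\in X).\tag{3.1}$$

Indeed, both sides are homomorphisms on the first-level stabilizer, and they agree on its generators $a^{-x}ba^x$.

Let $j\ge1$ be the last level fixed pointwise by $d$. Some section $f=d_v$ with $v\in X^{j-1}$ fixes the first level but not the second. By (3.1), $\beta(d_{vx})\ne0$ for some $x$. Thus $\Lambda_d$ has non-zero sum over the $d$-invariant set of rays through $vx$.

Since $d$ has finite order, some finite $d$-orbit has non-zero sum $\eta$. Let $k$ be its length. As $\Lambda_d(\xi)=\Lambda_{g'}(\xi)-\Lambda_g(\xi d)$, this orbit contains a ray $\zeta\in S(g)\cup S(g')$.

By (2.3), $d^k$ fixes $\zeta$ and $\Lambda_{d^k}(\zeta)=\eta$. Hence $\zeta=zo$ for a vertex $z$ with $(d^k)_z=b^\eta$. Let $l$ be the level of $z$.

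All but at most $pl$ of the vertices steered by $\zeta$ have the form $w=z0^iy$ with $e_y\ne0$. The element $d^k$ fixes such a vertex and has section $a^{\eta e_y}$ there. Since $p$ is prime, $d^k$ acts on $\Gamma(w)$ as a $p$-cycle. By Cauchy–Schwarz,

$$\Big(\max_{\Gamma(w)}u-\min_{\Gamma(w)}u\Big)^2\le p\sum_{\xi\in\Gamma(w)}\big((ud^k)(\xi)-u(\xi)\big)^2.$$

These gates are disjoint. Therefore

$$\mathcal E(u,\zeta)\le pl+p\|ud^k-u\|^2\le pl+pk^2\|ud-u\|^2=pl+pk^2\|ug'-ug\|^2.\qquad∎$$

## 4. Random incompressible products

Throughout this section assume $h>0$, fix an integer $L\ge2$, and put

$$\rho=\frac{\log(3/2)}{12\log p}.$$

A *random product* is a random tuple $(Y_1,\dots,Y_K)\in\mathcal I_n^K$, with $n>L$, such that $W=Y_1\cdots Y_K$ always lies in $\mathcal I_{Kn}$. Put

$$P_t=Y_1\cdots Y_t,\qquad S_t=S(Y_t)P_{t-1}^{-1}.$$

Concatenating shortest words for the $Y_t$ arranges $S(W)=S_1\sqcup\dots\sqcup S_K$ as a chain, with the parts in this order. The *density* of a random subset of $S(W)$ is its expected cardinality divided by $Kn$.

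For $z\in\partial_L(Y_t)$, the *packet* $(t,z)$ is the set of rays of $S_t$ through $zP_{t-1}^{-1}$. It has $|(Y_t)_z|\le L$ elements, and the packets partition $S(W)$. For $\zeta$ in the packet $(t,z)$, put

$$v(\zeta)=zP_{t-1}^{-1},\qquad\mu(\zeta)=|W_{v(\zeta)}|.$$

Thus $\mu(\zeta)$ counts the rays from all $K$ blocks that pass through $v(\zeta)$.

A given vertex equals $v(\zeta)$ for at most $KL$ rays $\zeta$. So (2.5) gives

$$\text{density of }\{\mu>R\}\le3KL/R\qquad(R\ge2).\tag{4.1}$$

Also, by (2.4):

> **(4.2)** For $R\ge2$, at most $\log_{3/2}\mu(\zeta)$ vertices of $T_R(W)$ lie on $\zeta$ at or below $v(\zeta)$.

### Choosing a scale

We first find a scale at which different blocks visit the same parts of the tree.

**Lemma 5.** *Let $K$ be sufficiently large in terms of $L$. For every $n_0>L$ there is a random product with $n\ge n_0$ such that*

$$H(W)\ge hKn\qquad\text{and}\qquad\text{density of }\{\mu>K^\rho\}\ge2\rho.\tag{4.3}$$

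*Proof.* For incompressible $g$ with $|g|>L$, let $D(g)$ be the mean level at which the rays of $S(g)$ meet $\partial_L(g)$. Equivalently, it is the mean number of vertices of $T_L(g)$ on these rays. By (2.5), $D(g)\le3|g|/L$.

We have $\sum_{z\in\partial_L(g)}p^{-\operatorname{level}(z)}=1$, and each $z$ lies on at most $L$ rays of $S(g)$. Jensen's inequality gives $p^{-D(g)}\le L/|g|$, that is,

$$D(g)\ge\log_p(|g|/L).$$

Let $J$ be large, and choose $f$ uniformly from $\mathcal I_{n_0K^J}$. Cut a fixed shortest word for $f$ into $K^J$ subwords of length $n_0$. For $0\le j\le J$, group these into consecutive batches of $K^j$ subwords. Let $f^{(j)}$ be the element represented by a uniformly chosen batch. By concavity and subadditivity of entropy,

$$H(f^{(j)})\ge H(f)/K^{J-j}\ge hn_0K^j.$$

Now $\mathbb ED(f^{(J)})\ge J\log_pK$, whereas $\mathbb ED(f^{(0)})\le3n_0/L$. If $J$ is large enough, some $j<J$ therefore satisfies

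$$\mathbb ED(f^{(j+1)})-\mathbb ED(f^{(j)})\ge\tfrac12\log_pK.\tag{4.4}$$

Take $n=n_0K^j$ and $W=f^{(j+1)}$, with its decomposition into $K$ batches $Y_1,\dots,Y_K$. For uniformly random $t$, the element $Y_t$ is distributed as $f^{(j)}$.

Choose $\zeta$ uniformly from $S(W)$. The expected level of $v(\zeta)$ is $\mathbb ED(f^{(j)})$. By (4.2), the left side of (4.4) is at most $\mathbb E\log_{3/2}\mu(\zeta)$. Hence $Z=\log_K\mu(\zeta)$ satisfies $\mathbb EZ\ge6\rho$.

By (4.1), for large $K$,

$$\mathbb E\max(Z-2,0)\le\int_2^\infty3LK^{1-s}\,ds=\frac{3L}{K\log K}\le\rho.$$

Thus $6\rho\le\mathbb EZ\le\rho+2\,\mathbb P(Z>\rho)+\rho$, so $\mathbb P(Z>\rho)\ge2\rho$. ∎

### Predicting the past from the future

For a random product and $0\le t\le K$, put

$$U_t=S(P_t^{-1})=S(P_t)P_t,\qquad u_t(\xi)=\mathbb P(\xi\in U_t\mid Y_{t+1},\dots,Y_K).$$

Each $u_t$ is a random finitely supported function with values in $[0,1]$, and $u_0=0$. Since the sets $S_i$ are disjoint, $U_t$ never meets $S(Y_{t+1}\cdots Y_K)$. Therefore

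$$u_t=0\quad\text{on }S(Y_{t+1}\cdots Y_K).\tag{4.5}$$

**Lemma 6.** $\displaystyle\sum_{t=1}^K\mathbb E\|u_{t-1}Y_t-u_t\|^2\le4Kn$.

*Proof.* We have $U_t=(U_{t-1}\sqcup S(Y_t))Y_t$. Hence

$$\phi_t:=(u_{t-1}+\mathbf 1_{S(Y_t)})Y_t=\mathbb E[\mathbf 1_{U_t}\mid Y_t,\dots,Y_K],$$

and so $u_t=\mathbb E[\phi_t\mid Y_{t+1},\dots,Y_K]$. By (4.5), $\|\phi_t\|^2=\|u_{t-1}\|^2+n$. Conditional expectation is an orthogonal projection, so

$$\mathbb E\|\phi_t-u_t\|^2=\mathbb E\|u_{t-1}\|^2+n-\mathbb E\|u_t\|^2.$$

The sum over $t$ is at most $Kn$. Finally, $\|u_{t-1}Y_t-u_t\|^2\le2\|\phi_t-u_t\|^2+2n$. ∎

### Many packets have large energy

Given $B>0$, call the packet $(t,z)$ *marked* if

$$\mathcal E(u_{t-1}^z,\xi)\ge B\quad\text{for every }\xi\in S((Y_t)_z).$$

Which packets of the $t$-th block are marked depends only on $Y_t,\dots,Y_K$.

**Lemma 7.** *Let $K$ be sufficiently large in terms of $L$ and $B$. For every random product satisfying (4.3), the union of the marked packets has density at least $\rho$.*

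*Proof.* Put

$$R=K^\rho,\qquad M=\Big\lfloor\frac{\log R}{2\log(8p)}\Big\rfloor,\qquad M'=M+\lceil2\log_{3/2}K\rceil.$$

For large $K$ we have $M'\le cM$, where $c$ depends only on $p$. Put $\tau=\rho/(8p^3cL)$. We discard three kinds of rays.

*First, discard the rays with $\mu>K^2$.* By (4.1), their density is at most $3L/K$.

*Second, discard the rays that properly steer fewer than $M/(2p)$ vertices in the $M$ levels below their vertex in $\partial_R(W)$.* The rays through a vertex of $\partial_R(W)$ form a chain once that prefix is deleted. There are at most $3pKn/R$ such chains. By Lemma 3 and Markov's inequality, the discarded density is at most

$$2^{M/(2p)}\Big(\theta^M+\frac{3p(4p)^M}{R}\Big)\le\big(2^{1/(2p)}\theta\big)^M+\frac{3p}{\sqrt R}.$$

This tends to $0$ as $K\to\infty$, because $2^{1/(2p)}\theta\le e^{(\log2-1)/(2p)}<1$.

For the third kind, call a vertex $w$ *$t$-faint* if $\Gamma(w)$ contains a point of $U_{t-1}$ at which $u_{t-1}<\tau$. By the definition of $u_{t-1}$, each vertex is $t$-faint with probability at most $p\tau$, conditionally on $Y_t,\dots,Y_K$.

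*Third, discard a ray $\zeta$ in the packet $(t,z)$ if $\zeta P_{t-1}$ steers at least $M/(4p)$ $t$-faint vertices in the $M'$ levels below $z$.* Each ray of $S(Y_t)$ steers at most $pM'$ vertices in this range, and these vertices are determined by $Y_t$. By Markov's inequality, the discarded density is at most

$$\frac{p^2M'\tau}{M/(4p)}\le\frac{\rho}{2L}.$$

For large $K$, the total discarded density is at most $\rho/L$. The union of the packets containing a discarded ray then has density at most $\rho$. Since $\mu$ is constant on packets, (4.3) shows that the packets with $\mu>R$ and no discarded ray have total density at least $\rho$. We claim that all these packets are marked.

Let $\zeta$ lie in such a packet $(t,z)$. Since $R<\mu(\zeta)\le K^2$, its vertex in $\partial_R(W)$ is below $v(\zeta)$, by at most $2\log_{3/2}K$ levels, using (4.2). So $\zeta$ properly steers at least $M/(2p)$ vertices in the $M'$ levels below $v(\zeta)$.

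These vertices form an antichain, and at most $L$ rays of $S_t$ pass through $v(\zeta)$. Hence all but at most $L$ of these vertices lie on no ray of $S_t$. Each remaining vertex $w$ lies on a ray of $S_1\cup\dots\cup S_{t-1}$ and on a ray of $S_{t+1}\cup\dots\cup S_K$.

Put $w'=wP_{t-1}$. Apply Lemma 1(b) to the incompressible elements $P_{t-1}^{-1}$ and $Y_t\cdots Y_K$. It shows that $\Gamma(w')$ meets both $U_{t-1}$ and $S(Y_t\cdots Y_K)$.

By (4.5), the minimum of $u_{t-1}$ on $\Gamma(w')$ is $0$. Its maximum is at least $\tau$ unless $w'$ is $t$-faint. Writing $\zeta P_{t-1}=z\xi$, we obtain

$$\mathcal E(u_{t-1}^z,\xi)\ge\tau^2\Big(\frac M{4p}-L\Big).$$

Since $\tau$ does not depend on $K$, this is at least $B$ for large $K$. ∎

## 5. Proof of Theorem A

The group $G$ is infinite, since it is transitive on every level [DFG, Lemma 2.2]. Being finitely generated and periodic, it is not virtually nilpotent. By Gromov's theorem [Gro], its growth is not polynomial.

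Suppose that its growth is exponential. Then $h>0$ by Lemma 2.

### Step 1. Constants

Put $\varepsilon=h\rho/20$. Choose $C\ge1$ with $\#\mathcal I_k\le Ce^{(h+\varepsilon)k}$ for all $k\ge0$. Then make the following choices, in order.

1. Choose $L\ge2$ with
$$\frac{4p}{L}\max\{\log(2p(L+2)),\ \log(2C)\}\le\varepsilon.\tag{5.1}$$
2. Put $B=C_L(1+512L/\rho^2)$, with $C_L$ from Lemma 4.
3. Choose $K$ large enough for Lemmas 5 and 7.
4. Choose $n_0>L$ so that $\delta(n):=\log\#\mathcal I_n-hn$ satisfies $2K^2\delta(n)\le\varepsilon n$ for all $n\ge n_0$.

Take a random product from Lemma 5, and write $\delta=\delta(n)\ge0$.

By Lemma 7, there are at least $\rho K/2$ indices $t$ for which the marked packets of the $t$-th block have expected total size at least $\rho n/2$. By Lemma 6, one of these indices satisfies $\mathbb E\|u_{t-1}Y_t-u_t\|^2\le8n/\rho$. Fix it, and write

$$Q=(Y_1,\dots,Y_{t-1}),\qquad g=Y_t,\qquad F=(Y_{t+1},\dots,Y_K),\qquad u=u_{t-1}.$$

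Call $z\in\partial_L(g)$ marked if the packet $(t,z)$ is marked. Then

$$\mathbb E\sum_{z\text{ marked}}|g_z|\ge\frac{\rho n}2,\qquad\mathbb E\|ug-u_t\|^2\le\frac{8n}\rho.\tag{5.2}$$

Both $u$ and the marks are functions of $(g,F)$, and $u_t$ is a function of $F$.

### Step 2. Approximating $u$ while revealing little about $g$

We have $H(Q,g,F)\ge H(W)\ge hKn$, and each $Y_i$ has entropy at most $hn+\delta$. Hence

$$H(g\mid F)\ge H(g\mid Q,F)\ge hn-(K-1)\delta,\qquad I(g;Q\mid F)\le K\delta.$$

Given $(g,F)$, draw independent samples $Q_1,\dots,Q_K$ from the conditional law of $Q$. By conditional independence,

$$I(g;Q_1,\dots,Q_K\mid F)\le\sum_{i=1}^KI(g;Q_i\mid F)\le K^2\delta.$$

Consequently,

$$H(g\mid F,Q_1,\dots,Q_K)\ge hn-2K^2\delta\ge(h-\varepsilon)n.\tag{5.3}$$

The set $U_{t-1}$ is a function $U(Q)$ of $Q$, and it has at most $Kn$ elements. Put

$$\tilde u=\frac1K\sum_{i=1}^K\mathbf 1_{U(Q_i)}.$$

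Given $(g,F)$, the summands are independent, with mean $u$ and squared norm at most $Kn$. So

$$\mathbb E\|\tilde u-u\|^2\le n.\tag{5.4}$$

Define the *outline* to be the finite tree $T_L(g)\cup\partial_L(g)$, with each vertex $v$ labelled by $\alpha(g_v)$, by $\min(|g_v|,L+1)$, and by whether it is a marked leaf.

By (2.5), this tree has at most $4pn/L$ vertices. The list of labels in breadth-first order determines the outline, even after padding the list to a fixed length. By (5.1), the outline therefore has entropy at most $\varepsilon n$.

Let $\Phi$ consist of $F$, the samples $Q_1,\dots,Q_K$, and the outline. Then (5.3) gives

$$H(g\mid\Phi)\ge(h-2\varepsilon)n.\tag{5.5}$$

### Step 3. A second copy of $g$

Given $\Phi$, let $g'$ be an independent sample from the conditional law of $g$. Let $u'$ be the same function of $(g',F)$ as $u$ is of $(g,F)$.

The pairs $(g,\Phi)$ and $(g',\Phi)$ have the same law, and $u_t$ and $\tilde u$ are functions of $\Phi$. So the norm bounds in (5.2) and (5.4) also hold with $g',u'$ in place of $g,u$. Now

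$$ug-ug'=(ug-u_t)+(u_t-u'g')+(u'-\tilde u)g'+(\tilde u-u)g'.$$

By Minkowski's inequality,

$$\mathbb E\|ug-ug'\|^2\le\big(2\sqrt{8n/\rho}+2\sqrt n\big)^2\le64n/\rho.$$

Exchanging the roles of $g$ and $g'$ gives the same bound for $u'$. Thus

$$\mathbb E\big(\|ug-ug'\|^2+\|u'g-u'g'\|^2\big)\le128n/\rho.\tag{5.6}$$

### Step 4. The two copies agree at most marked vertices

The outline is part of $\Phi$, so $(g,F)$ and $(g',F)$ have the same outline almost surely. In particular, $g$ and $g'$ have the same set $\partial=\partial_L(g)$ and the same marks. For every $z\in\partial$ we also have

$$zg=zg',\qquad\alpha(g_z)=\alpha(g'_z),\qquad|g_z|=|g'_z|\le L.$$

The first of these equalities gives

$$\|ug-ug'\|^2=\sum_{z\in\partial}\|u^zg_z-u^zg'_z\|^2,$$

and likewise for $u'$.

Let $\mathcal D$ be the set of marked $z$ with $g_z\ne g'_z$. For $z\in\mathcal D$, apply Lemma 4 to $g_z,g'_z$, obtaining a ray $\zeta\in S(g_z)\cup S(g'_z)$.

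If $\zeta\in S(g_z)$, then $\mathcal E(u^z,\zeta)\ge B$ because $z$ is marked. Hence

$$\|u^zg_z-u^zg'_z\|^2\ge B/C_L-1=512L/\rho^2.$$

If $\zeta\in S(g'_z)$, the same holds with $u'$ in place of $u$. By (5.6),

$$\mathbb E\,\#\mathcal D\le\frac{\rho n}{4L}.$$

Since $\sum_{z\in\partial}|g_z|=n$, this and (5.2) give

$$\mathbb E\sum_{z\in\partial:\ g_z\ne g'_z}|g_z|\le\Big(1-\frac\rho2\Big)n+L\,\mathbb E\,\#\mathcal D\le\Big(1-\frac\rho4\Big)n.\tag{5.7}$$

### Step 5. The contradiction

Given $\Phi$ and $g'$, the element $g$ is determined by the subset $\{z\in\partial:g_z\ne g'_z\}$ and by its sections at that subset. The subset has at most $2^{\#\partial}$ possible values, where $\#\partial\le4pn/L$. Each section is incompressible of known length, so it has at most $Ce^{(h+\varepsilon)|g_z|}$ possible values.

Using conditional independence, (5.7) and (5.1), we get

$$\begin{aligned}H(g\mid\Phi)=H(g\mid\Phi,g')&\le\frac{4pn}L\log(2C)+(h+\varepsilon)\Big(1-\frac\rho4\Big)n\\&\le\Big(h-\frac{h\rho}4+2\varepsilon\Big)n=(h-3\varepsilon)n.\end{aligned}$$

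This contradicts (5.5). Hence $G$ has subexponential growth, and Theorem A is proved. ∎

## 6. GGS-groups of exponential growth

### Proof of Theorem B

Put $q=p^{r-1}\ge217$ and $m=pq$. We construct long words whose $b$-exponents can be changed independently by multiples of $q$, with different choices giving different elements.

**The group.** Put

$$\begin{aligned}D_+&=\{15,19,23,27,-17,-18,-19,-20\},\\ D_-&=\{14,18,22,26,-21,-22,-23,-24\}.\end{aligned}$$

Choose $\lambda\in\{3,4\}$ coprime to $p$. Define

$$e_1=1,\qquad e_{-1}=-1,\qquad e_{pd}=\pm p,\quad e_{p\lambda d}=\mp p\quad(d\in D_\pm),$$

and let all other entries be zero. This is consistent: we have $|d|\le27$ and $42\le|\lambda d|\le108$, and the integers in $[-108,108]$ are distinct modulo $q$.

The non-zero entries cancel in pairs whose indices have the same $p$-adic valuation. So (1.1) holds and $G$ is periodic. A periodic GGS-group whose defining vector is non-zero modulo $p$ is regular branch over $\gamma_3(G)$ [DFG, Corollary 2.12]. Since $e_1=1$, this applies to $G$, and $b$ has order $m$.

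**The words.** Let $(z_k)_{k\in\mathbb Z}$ have period $8$, with

$$(z_0,\dots,z_7)=(0,1,2,3,16,20,24,28).$$

Put $s_k=z_k-z_{k+1}$, and note that

$$s_0=s_1=s_2,\qquad s_4=s_5=s_6.\tag{6.1}$$

For $0\le i,k\le7$, inspection of $D_\pm$ shows that

$$e_{p(z_i-z_k)}=\begin{cases}p&\text{if }i\le3,\ k=5,\ \text{ or }\ i\ge4,\ k=1,\\-p&\text{if }i\le3,\ k=6,\ \text{ or }\ i\ge4,\ k=2,\\0&\text{otherwise.}\end{cases}\tag{6.2}$$

For a sequence $\epsilon=(\epsilon_k)_{0\le k<8^j}$ in $\mathbb Z/m\mathbb Z$, put

$$w(\epsilon)=\prod_{k=0}^{8^j-1}a^{-pz_k}b^{\epsilon_k}a^{pz_k}.$$

The $a$-exponent between the $k$-th $b$-syllable and the next is $ps_k$. Write $\epsilon^{(i)}=(\epsilon_{8t+i})_t$ for $0\le i\le7$.

Call every sequence of length $1$ *admissible*. For $j\ge1$, call a sequence of length $8^j$ admissible if all eight sequences $\epsilon^{(i)}$ are admissible and

$$\epsilon_{8t+1}-\epsilon_{8t+2}\equiv s_{t-1},\qquad\epsilon_{8t+5}-\epsilon_{8t+6}\equiv s_t\pmod q\tag{6.3}$$

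for all $0\le t<8^{j-1}$. Admissibility depends only on $\epsilon$ modulo $q$.

**Admissible sequences exist for every $j$.** By induction, adding a constant to all terms preserves admissibility. So does adding the sequence $(s_k)_k$ or $(s_{k-1})_k$. Indeed, this preserves (6.3) by (6.1), and it changes each $\epsilon^{(i)}$ by a constant.

Given an admissible sequence $\eta$ of length $8^{j-1}$, put

$$\epsilon_{8t+1}=\eta_t+s_{t-1},\qquad\epsilon_{8t+5}=\eta_t+s_t,\qquad\epsilon_{8t+i}=\eta_t\quad(i\ne1,5).$$

Then $\epsilon$ is admissible of length $8^j$.

**Different lifts give different elements.** Let $\epsilon$ be admissible of length $8^j$, with $j\ge1$. The section of $w(\epsilon)$ at the first-level vertex $pz_i$ has $b$-syllables $b^{\epsilon_{8t+i}}$. By (6.2) and (6.3), the $a$-exponent between the $t$-th of these and the next is $ps_t$. Hence

$$w(\epsilon)_{pz_i}=a^{\gamma_i}\,w(\epsilon^{(i)})\,a^{\gamma_i'}.$$

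The exponents $\gamma_i,\gamma_i'$ depend only on $\epsilon$ modulo $q$, because all entries in (6.2) are divisible by $p$.

Suppose that $\epsilon,\epsilon'$ are admissible, congruent modulo $q$, and satisfy $w(\epsilon)=w(\epsilon')$. Induction on $j$ now gives $\epsilon=\epsilon'$. The base case holds because $b$ has order $m$.

Each admissible sequence is congruent modulo $q$ to $p^{8^j}$ sequences, all admissible. So $G$ has at least $p^{8^j}$ elements expressible with at most $8^j$ $b$-syllables. Its growth is exponential. ∎

### Proof of Proposition C

The argument is modelled on that for the Basilica group [GŻ]. Put $y_j=b^ja^{-j}$ for $j=1,2$. Define twisted sections by

$$g\langle x\rangle=a^{-x}g_x\,a^{xg}\qquad(x\in X).$$

They satisfy $(gg')\langle x\rangle=g\langle x\rangle\,g'\langle xg\rangle$. Since $xy_j=x-j$, we have

$$y_j\langle0\rangle=y_j,\qquad y_j\langle x\rangle=1\quad(x\ne0).$$

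Thus the twisted section at $0$ of a positive word in $y_1,y_2$ is obtained by deleting some letters. The first letter is kept. The second, if there is one, is deleted.

Suppose two distinct positive words represent the same element, and choose them with least total length. Then they begin with different letters, or one is empty. Taking twisted sections at $0$ gives another relation of this form. It is shorter unless both words have length at most $1$. But $1,y_1,y_2$ act differently on the first level when $m\ge3$. This is a contradiction. ∎

## References

[B02] L. Bartholdi, *Groups of intermediate growth*, preprint, arXiv:math/0201293.

[B05] L. Bartholdi, *Lie algebras and growth in branch groups*, Pacific J. Math. 218 (2005), 241–282.

[BE] L. Bartholdi and A. Erschler, *Growth of permutational extensions*, Invent. Math. 189 (2012), 431–455.

[BKN] L. Bartholdi, V. Kaimanovich and V. Nekrashevych, *On amenability of automata groups*, Duke Math. J. 154 (2010), 575–598.

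[BP] L. Bartholdi and F. Pochon, *On growth and torsion of groups*, Groups Geom. Dyn. 3 (2009), 525–539.

[BŠ] L. Bartholdi and Z. Šunić, *On the word and period growth of some groups of tree automorphisms*, Comm. Algebra 29 (2001), 4923–4964.

[DFG] E. Di Domenico, G. A. Fernández-Alcober and N. Gavioli, *GGS-groups over primary trees: Branch structures*, arXiv:2202.09896.

[E] A. Erschler, *Boundary behavior for groups of subexponential growth*, Ann. of Math. 160 (2004), 1183–1210.

[F] D. Francoeur, *On the subexponential growth of groups acting on rooted trees*, Groups Geom. Dyn. 14 (2020); arXiv:1702.08047.

[FG] J. Fabrykowski and N. Gupta, *On groups with sub-exponential growth functions. II*, J. Indian Math. Soc. 56 (1991), 217–228.

[Gri] R. I. Grigorchuk, *Degrees of growth of finitely generated groups and the theory of invariant means*, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984), 939–985.

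[Gro] M. Gromov, *Groups of polynomial growth and expanding maps*, Publ. Math. IHÉS 53 (1981), 53–73.

[GS] N. Gupta and S. Sidki, *On the Burnside problem for periodic groups*, Math. Z. 182 (1983), 385–388.

[GŻ] R. I. Grigorchuk and A. Żuk, *On a torsion-free weakly branch group defined by a three state automaton*, Internat. J. Algebra Comput. 12 (2002), 223–246.

[V] T. Vovkivsky, *Infinite torsion groups arising as generalizations of the second Grigorchuk group*, in: Algebra (Moscow, 1998), de Gruyter, 2000, 357–377.
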